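\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\init}{\mathrm{in}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Db}{\overline{D}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
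\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Gr\"obner deformation and nowhere-zero vectors]{Gr\"obner deformation, the Frobenius trace and the Alon--Jaeger--Tarsi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_1,\ldots,X_n$ and $\ell_1,\ldots,\ell_n$ be two bases of linear forms over a field of odd characteristic $p$. We show that $(X_1\cdots X_n\,\ell_1\cdots\ell_n)^{(p-3)/2}$ does not belong to $(X_1^p,\ldots,X_n^p)$, and that the exponent is optimal. It follows that the Alon--Jaeger--Tarsi conjecture holds for every prime $p\geq 5$. We also show that an irredundant cover of $\FF_p^n$ by hyperplanes with spanning normals has more than $pn/4$ members, which is the right order of magnitude, and we prove Kahn's permanent conjecture in characteristic $0$.
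\end{abstract}

\maketitle

\section{Introduction}

This note is about the following question, which comes from the theory of nowhere-zero flows.

\begin{question}\label{q1}
Let $M\in\GL_n(\FF_q)$. Is there $x\in\FF_q^n$ such that neither $x$ nor $Mx$ has a zero entry?
\end{question}

The answer can be negative for $q\leq 3$. Jaeger \cite{Ja} conjectured in 1981 that it is positive for $q=5$. Alon and Tarsi \cite{AT} extended the conjecture to all $q\geq4$ and proved it when $q$ is not a prime. The best result known to us for prime fields is due to Nagy and Pach \cite{NP}, who settled the primes $p>61$, $p\neq79$. In Theorem \ref{t:ajt} we prove the conjecture for all primes $p\geq5$, including Jaeger's original case. In fact one may forbid $(p-3)/2$ arbitrary values for each entry of $x$ and of $Mx$.

\bigskip

Let $S=K[X_1,\ldots,X_n]$, where $K$ is a field of characteristic $p>0$, and let $\mm^{[p]}=(X_1^p,\ldots,X_n^p)$. By the polynomial method of \cite{AT}, Question \ref{q1} leads to a problem of commutative algebra.

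\begin{question}\label{q2}
Which products of linear forms lie outside $\mm^{[p]}$?
\end{question}

Theorem \ref{t:main} gives a sufficient condition in terms of the matroid of the forms, with no dependence on $n$. For two bases the condition is sharp (Corollary \ref{c:two} and Example \ref{e:hasse}).

The same theorem applies to a problem studied by Szegedy \cite{Sz}: find the least size $f_p(n)$ of an irredundant cover of $\FF_p^n$ by affine hyperplanes whose linear parts span the dual space. Nagy, Pach and Tomon \cite{NPT} obtained a lower bound of order $n\log p/\log\log p$. We show that $f_p(n)>\lceil p/4\rceil n$ (Theorem \ref{t:cover}), which is within a factor $4$ of the trivial upper bound. Finally, a conjecture of Kahn (see \cite{Yu1}) predicts that, for an invertible $n\times n$ matrix $M$, some $n\times n$ submatrix of $[M\ M]$ has nonzero permanent. Theorem \ref{t:kahn} proves this in characteristic $0$.

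\bigskip

The approach shares its use of the Frobenius trace and of initial forms with the work of Koley and Varbaro \cite{KV}. They read the presence of one monomial in a polynomial as the nonvanishing of the Frobenius trace, and they follow the trace along the degeneration given by a weight \cite[Proposition 3.9]{KV}. This lets them draw conclusions from a comparison between the order of vanishing along a prime ideal and its height \cite[Theorem 3.13]{KV}. They go from a monomial to the trace, and we go in the opposite direction. The primes are those of the flats of a hyperplane arrangement, and each flat gives a weight. Here we degenerate a whole logarithmic de Rham complex, whose top cohomology carries the trace. Its initial complex is a tensor product, and this makes an induction possible.

Some ideas are borrowed. Logarithmic de Rham complexes were used to prove surjectivity of the trace, for large $p$, by Hara \cite{Ha} and by Mehta and Srinivas \cite{MS}. Proposition \ref{p:esv} is a version of a vanishing theorem of Esnault, Schechtman and Viehweg \cite{ESV}; see also Eur \cite{Eur} for arbitrary characteristic. The resolution in Section \ref{s:frob} is Tate's construction \cite{Ta}. The idea of strengthening the statement to a degree bound under a density hypothesis was prompted by Yu's work on additive bases in characteristic $3$ \cite{Yu2}.

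\section{Gr\"obner deformations of logarithmic forms}\label{s:log}

In this section $K$ is an algebraically closed field of any characteristic. An \emph{arrangement} $\cA$ consists of a $K$-vector space $V$ of dimension $n\geq0$ and a finite family $(\ell_e)_{e\in E}$ of nonzero linear forms spanning $V^*$. Repetitions are allowed. We put $S=K[V]=K[X_1,\ldots,X_n]$ and $dX=dX_1\wedge\cdots\wedge dX_n$.

For $J\subset E$, let $\rk J$ be the dimension of the span of the $\ell_e$ with $e\in J$. For $c\in\RR^E$, put $c(J)=\sum_{e\in J}c_e$. For $c\in\ZZ^E$, put
\[
\ell^c=\prod_{e\in E}\ell_e^{c_e},\qquad \ell^{c-1}=\prod_{e\in E}\ell_e^{c_e-1}.
\]
A \emph{flat} is a nonempty subset $Z\subset E$ whose rank increases when any other element is added. Let $V_Z\subset V$ be the common zero set of the forms in $Z$. A flat gives two arrangements:
\[
\cA_Z=\big(V/V_Z,(\ell_e)_{e\in Z}\big),\qquad \cA^Z=\big(V_Z,(\ell_e|_{V_Z})_{e\notin Z}\big).
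\]
The flats of $\cA_Z$ are the flats $W\subset Z$. Those of $\cA^Z$ are the sets $W\setminus Z$, for flats $W\supsetneq Z$.

Let $\pi:Y=Y(\cA)\to V$ be the wonderful model of De Concini and Procesi for the set of all flats. We use the following two standard descriptions \cite{DP,Li}.

\begin{itemize}
\item[(W1)] $Y$ is obtained by blowing up the strict transforms of the $V_Z$, in order of nondecreasing dimension. A center of codimension $1$ counts as its own exceptional divisor. When the turn of $Z$ comes, the previous exceptional divisors form a simple normal crossing divisor. The center is $Y(\cA^Z)$; it is transversal to this divisor and meets it in the boundary of $Y(\cA^Z)$. The \emph{boundary} of $Y$ is the sum $D=\sum_ZD_Z$ of all the exceptional divisors.
\item[(W2)] Choose flats $Z_1\subset\cdots\subset Z_n=E$ with $\rk Z_i=i$, and elements $e_i\in Z_i\setminus Z_{i-1}$, where $Z_0=\emptyset$. Define $t_1,\ldots,t_n$ by $\ell_{e_i}=t_it_{i+1}\cdots t_n$. For $e\in Z_i\setminus Z_{i-1}$ we have $\ell_e=u_et_i\cdots t_n$, where $u_e\in K[t_1,\ldots,t_{i-1}]$ has nonzero constant term. The \emph{charts} $\Spec K[t_1,\ldots,t_n][\prod_eu_e^{-1}]$ cover $Y$. On such a chart $D_{Z_i}=\{t_i=0\}$, and no other $D_Z$ meets the chart.
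\end{itemize}

In particular, the divisor of $\ell_e$ on $Y$ is $\sum_{Z\ni e}D_Z$. If $n\geq1$, then $\Yb=\Yb(\cA)=D_E$ is an iterated blow-up of $\PP(V)$ along smooth centers, and $Y$ is the total space of the pullback $\cO(-1)$ to $\Yb$ of the tautological bundle. For $Z\neq E$ we put $\Db_Z=D_Z\cap\Yb$, and we let $\Db=\sum_{Z\neq E}\Db_Z$.

\begin{definition}
For an integer valued function $b$ on the set of flats, let
\[
\cC(b)=\cC_{\cA}(b)=\Omega^\bullet_Y(\log D)\Big(-\sum_Zb(Z)D_Z\Big).
\]
This is a subcomplex of the de Rham complex of rational forms. We write $[Z]$ for the characteristic function of the single flat $Z$, and $\delta=\sum_Z[Z]$ for the constant function $1$. If $n\geq1$, let $\cL(b)=\cL_{\cA}(b)=\cC(b)/\cC(b+[E])$, a complex on $\Yb$.
\end{definition}

A vector $c\in\ZZ^E$ is also regarded as the function $Z\mapsto c(Z)$, so that $\cC(b+c)=\ell^c\,\cC(b)$. The unit vector of $j\in E$ is denoted by $\one_j$; as a function it is $\sum_{Z\ni j}[Z]$.

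The cohomology of a complex of sheaves always means hypercohomology. It is graded by $\deg X_i=\deg dX_i=1$, and it can be computed by the \v{C}ech complex of the charts. On a chart, $t_n$ has degree $1$ and the other $t_i$ have degree $0$. Hence the cohomology of $\cC(b)$ lives in degrees $\geq b(E)$, and
\begin{equation}\label{eq:lowest}
H^i(\Yb,\cL(b))=H^i(Y,\cC(b))_{b(E)}.
\end{equation}
The same holds for the single terms of these complexes. Contraction with the Euler field $t_n\partial/\partial t_n$ is a homotopy between $0$ and multiplication by the degree. Therefore
\begin{equation}\label{eq:euler}
\cL(b)\ \text{ is acyclic if }b(E)\neq0\text{ in }K.
\end{equation}

Let $Z$ be a flat of rank $r$. Choose coordinates such that $V_Z=\{X_1=\cdots=X_r=0\}$; this identifies $V$ with $V/V_Z\times V_Z$. Give $X_i$ and $dX_i$ weight $1$ for $i\leq r$, and weight $0$ for $i>r$. Every nonzero rational form $\eta$ has a component of lowest weight, its \emph{initial form} $\init_Z(\eta)$. For example, $\init_Z(\ell_e)$ is $\ell_e$ if $e\in Z$, and $\ell_e|_{V_Z}$ otherwise. So this weight degenerates $\cA$ to the product of $\cA_Z$ and $\cA^Z$. The next lemma describes its effect on $\cC(b)$.

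\begin{lemma}\label{l:initial}
Given $b$, define functions $b'$ and $b''$ on the flats of $\cA_Z$ and $\cA^Z$ by $b'(W)=b(W)$ and $b''(W\setminus Z)=b(W)-b(Z)$. Then $D_Z\cong\Yb(\cA_Z)\times Y(\cA^Z)$, and taking the component of weight $b(Z)$ gives an isomorphism of graded complexes
\[
\cC(b)/\cC(b+[Z])\ \cong\ \cL_{\cA_Z}(b')\boxtimes\cC_{\cA^Z}(b'').
\]
These isomorphisms commute with the inclusions $\cC(b_1)\subset\cC(b_2)$ for which $b_1(Z)=b_2(Z)$. They turn multiplication by $\ell_e$, for $e\notin Z$, into multiplication by $\ell_e|_{V_Z}$.
\end{lemma}

\begin{proof}
Take a chart with $Z_r=Z$. It determines a chart of $Y(\cA_Z)$ with coordinates $t'_1,\ldots,t'_r$ and a chart of $Y(\cA^Z)$ with coordinates $t''_{r+1},\ldots,t''_n$. Every pair of charts arises in this way. From the initial forms of the $\ell_e$ we get
\[
\init_Z(t_i)=t_i'\ \ (i<r),\qquad \init_Z(t_r)=\frac{t'_r}{t''_{r+1}\cdots t''_n},\qquad \init_Z(t_i)=t_i''\ \ (i>r).
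\]
Likewise, $\init_Z(u_e)$ is the corresponding unit on one of the two smaller charts. The initial forms above are algebraically independent; $t_r$ has weight $1$ and the other $t_i$ have weight $0$. So the lowest weight of a function is its order along $D_Z$. Moreover $\init_Z$ identifies the coordinate ring of $\{t_r=0\}$ with that of the product of $\{t_r'=0\}$ and the chart of $Y(\cA^Z)$. These identifications glue, since $\init_Z$ does not depend on the chart.

On the chart, $\cC(b)$ is a free module. A basis is given by the products of $t^b=\prod_it_i^{b(Z_i)}$ with the exterior monomials in the $\dlog t_i$. We have
\[
\init_Z(t^b)=\prod_{i\leq r}(t'_i)^{b(Z_i)}\prod_{i>r}(t''_i)^{b(Z_i)-b(Z)},\qquad \init_Z(\dlog t_i)=\dlog\init_Z(t_i).
\]
Thus our basis goes to a basis of the right hand side, viewed as a sheaf of rational forms homogeneous of weight $b(Z)$. The differential preserves weights, so we have an isomorphism of complexes. The compatibilities are clear from the construction.
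\end{proof}

\begin{lemma}\label{l:blowup}
There is a morphism $\rho:R\pi_*\cC(\delta)\to\Omega_V^\bullet$ in the derived category, which is the identity on $n$-forms. Its cone is obtained by successive extensions from the complexes $R\pi_*\cC_{\cA^Z}(\delta)$ on $V_Z$, where $Z$ runs through the flats. The same holds for each term $\cC^i(\delta)$ separately. Everything is compatible with the grading and, in characteristic $p$, linear over $p$-th powers.
\end{lemma}

\begin{proof}
Let $f:N'\to N$ be one of the blow-ups in (W1), with center $C=Y(\cA^Z)$. Let $B\subset N$ and $B'\subset N'$ be the sums of the exceptional divisors created so far. By transversality, restriction to $C$ gives an exact sequence
\[
0\to\cK\to\Omega^\bullet_N(\log B)(-B)\to\cC_{\cA^Z}(\delta)\to0.
\]
It is enough to show that pullback gives $\cK^i\cong Rf_*\big(\Omega^i_{N'}(\log B')(-B')\big)$ for all $i$; then $\rho$ is the composition of the resulting morphisms.

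\'Etale locally, $N=\mathbb{A}^r\times C$, the center is $0\times C$, and $B$ is pulled back from $C$. By the K\"unneth formula we may assume that $N=\mathbb{A}^r$, $B=0$ and $C$ is the origin. Then $\Omega^1_{N'}(\log B')$ is the pullback of $\cO_{\PP^{r-1}}(-1)^{\oplus r}$, so
\[
H^q\big(N',\Omega^i_{N'}(\log B')(-B')\big)=\bigoplus_{d\geq1}\textstyle\bigwedge^iK^r\otimes H^q(\PP^{r-1},\cO(d-i)).
\]
Since $d-i>-r$ for $i\leq r$, this vanishes for $q>0$. For $q=0$ it is the space of polynomial $i$-forms of positive degree, which is $\Gamma(N,\cK^i)$.
\end{proof}

\begin{cor}\label{c:vanish}
\begin{enumerate}
\item For $c\in\ZZ^E$ we have $H^q(Y,\cC^i(\delta+c))=0$ if $i+q>n$. So $\cC(\delta+c)$ and $\cL(\delta+c)$ have no cohomology above $H^n$.
\item $H^q(Y,\cC^i(\delta))_1=0$ for all $i\geq2$ and all $q$.
\end{enumerate}
\end{cor}

\begin{proof}
As sheaves, $\cC^i(\delta+c)\cong\cC^i(\delta)$. Both vanishing statements hold for $\Omega^i_V$, so they follow from Lemma \ref{l:blowup} by induction on $n$. For $\cL$ use \eqref{eq:lowest}.
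\end{proof}

\begin{proposition}\label{p:esv}
We have $H^q(Y,\Omega^i_Y(\log D))=0$ for all $i$ and all $q>0$.
\end{proposition}

\begin{proof}
We may assume $n\geq1$. Fix $j\in E$ and put $m=n-1$. We first claim that
\begin{equation}\label{eq:claim}
H^q(\Yb,\cL^i(\one_j-[E]))=0\quad\text{for all $i$ and all $q>0$}.
\end{equation}
This is trivial if $m=0$, so let $m\geq1$. The form $\dlog\ell_j$ splits the restriction of $\Omega^1_Y(\log D)$ to $\Yb$. Hence, for any $b$,
\begin{equation}\label{eq:split}
\cL^i(b)\cong\big(\Omega^i_{\Yb}(\log\Db)\oplus\Omega^{i-1}_{\Yb}(\log\Db)\big)\otimes\cO(b(E))\Big(-\sum_{Z\neq E}b(Z)\Db_Z\Big).
\end{equation}
The divisor $\sum_{j\in Z\neq E}\Db_Z$ belongs to $|\cO(1)|$. So we have to show that $\Omega^i_{\Yb}(\log\Db)\otimes\cO(-1)$ has no higher cohomology. By Serre duality this means that
\[
H^s\big(\Yb,\Omega^k_{\Yb}(\log\Db)(-\Db)\otimes\cO(1)\big)=0\quad\text{for all $k$ and all $s<m$}.
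\]
By \eqref{eq:lowest} and \eqref{eq:split}, this group is a summand of $H^s(Y,\cC^{k+1}(\delta))_1$. For $k\geq1$ it therefore vanishes by Corollary \ref{c:vanish}(2).

For $k=0$ the sheaf is $\cO_{\Yb}(-\sum_{Z\not\ni j}\Db_Z)$. An intersection of divisors $\Db_Z$ is nonempty exactly when the flats form a chain. In that case it is a product of varieties of the form $\Yb$, by Lemma \ref{l:initial}, so its structure sheaf has cohomology $K$. The Mayer--Vietoris resolution now identifies our group with $\widetilde H^{s-1}(\Sigma;K)$, where $\Sigma$ is the order complex of the poset of flats not containing $j$. Together with $\emptyset$, this poset is a geometric lattice with the principal filter of an atom removed. Wachs and Walker \cite{WW} proved that such posets are shellable. As $\Sigma$ is pure of dimension $m-1$, we get $\widetilde H^{s-1}(\Sigma;K)=0$ for $s<m$. This proves \eqref{eq:claim}.

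Now we use induction on $n$. Pass from $b=0$ to $b=\one_j$ by adding the functions $[Z]$ with $j\in Z$ one at a time, in order of nondecreasing rank. When $[Z]$ is added we have $b'=\one_j-[Z]$ and $b''=0$. By Lemma \ref{l:initial}, $\cC(0)/\ell_j\cC(0)$ thus has a filtration with quotients $\cL_{\cA_Z}(\one_j-[Z])\boxtimes\cC_{\cA^Z}(0)$. Their terms have no higher cohomology, by \eqref{eq:claim} for $\cA_Z$ and the inductive hypothesis for $\cA^Z$. So multiplication by $\ell_j$ is surjective on $H^q(Y,\cC^i(0))$ for $q>0$. This module lives in nonnegative degrees, hence it is zero.
\end{proof}

\begin{cor}\label{c:top}
Let $c\in\ZZ^E$. Every class in $H^n(Y,\cC(c))$ is represented by a global section of $\cC^n(c)$. Such a section has the form $g\,\ell^{c-1}dX$ with $g\in S$.
\end{cor}

\begin{proof}
The sheaves $\cC^i(c)\cong\cC^i(0)$ have no higher cohomology, which gives the first assertion. For the second, a global section of $\cC^n(0)$ is an $n$-form on $V$ with at most simple poles along the hyperplanes $\ell_e=0$, and no other poles.
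\end{proof}

\section{The Frobenius trace and products of linear forms}\label{s:frob}

Now let $K$ be algebraically closed of characteristic $p>0$, and let $P=K[X_1^p,\ldots,X_n^p]$. This ring and the ideal $\mm^{[p]}$ do not depend on the choice of linear coordinates. The de Rham differential is $P$-linear. By the K\"unneth formula, the cohomology of $\Omega^\bullet_S/\mm^{[p]}\Omega^\bullet_S$ is the exterior algebra on the classes of the $X_i^{p-1}dX_i$. In particular $H^i$ lives in degree $pi$, and $H^n$ is spanned by the class
\[
\tau=[X_1^{p-1}\cdots X_n^{p-1}dX].
\]
The class of $f\,dX$ is $\tau$ times the coefficient of $X_1^{p-1}\cdots X_n^{p-1}$ in $f$. In the notation of \cite{KV}, it is nonzero exactly when $\Tr(f)$ does not vanish at the origin. So $f\notin\mm^{[p]}$ as soon as $\tau$ is represented by a multiple of $f\,dX$.

As in \cite[Proposition 3.9]{KV}, if $\init_Z(f)\notin\mm^{[p]}$ then $f\notin\mm^{[p]}$. This alone does not give an induction, because $\cA^Z$ may have many more forms per dimension than $\cA$. We will instead lift $\tau$ to the complexes $\cC(\delta+c)$, raising $c$ by one unit at a time, and use Lemma \ref{l:initial} to bound the degrees of the obstructions.

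\subsection{A degree bound}

Let $U=\{u\in K^E:\sum_eu_e\ell_e^p=0\}$, and let $\Gamma(U)$ be its divided power algebra. Consider the complex
\[
\TT=P\otimes\textstyle\bigwedge(\eps_e:e\in E)\otimes\Gamma(U),\qquad \partial\eps_e=\ell_e^p,\qquad\partial u^{(k)}=u^{(k-1)}\sum_eu_e\eps_e.
\]
The $\eps_e$ have cohomological degree $-1$, the elements of $U$ have cohomological degree $-2$, and both have internal degree $p$. If $B\subset E$ indexes a basis of $V^*$, then $K^E=K^B\oplus U$. So $\TT$ is the tensor product of the Koszul complex on $(\ell_e^p)_{e\in B}$ with the resolution $\bigwedge U\otimes\Gamma(U)$ of $K$. Hence $\TT$ is a graded free resolution of $K$ over $P$.

For $I\subset E$ let $\eps_I$ be the corresponding exterior monomial. Let $c\setminus I$ be the vector obtained from $c$ by replacing the entries indexed by $I$ with $0$.

\begin{definition}
For $c\in\{0,\ldots,p-1\}^E$, let
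\[
\Psi(c)=\Psi_{\cA}(c)=\bigoplus_{I\subset E}\cC(\delta+c\setminus I)\otimes\eps_I\Gamma(U)\ \subset\ \cC(\delta)\otimes_P\TT=\Psi(0).
\]
\end{definition}

This is a subcomplex. Indeed, a term of $\partial$ either adds an element to $I$, which enlarges the coefficient sheaf, or removes an element $e$ and multiplies by $\ell_e^p$, which is divisible by $\ell_e^{c_e}$. In each internal degree the \v{C}ech complex of $\Psi(c)$ is bounded.

Fix a real number $\theta$ with $1/2\leq\theta\leq1$. For a graded complex $\cK$ put
\[
\sigma(\cK)=\sup\{d/p+\theta i\ :\ H^i(\cK)_d\neq0\},
\]
with $\sup\emptyset=-\infty$. The invariant $\sigma$ is subadditive on tensor products over $K$. For an exact triangle $\cK_1\to\cK_2\to\cK_3$ we have
\begin{equation}\label{eq:triangle}
\sigma(\cK_2)\leq\max\{\sigma(\cK_1),\sigma(\cK_3)\},\qquad\sigma(\cK_1)\leq\max\{\sigma(\cK_2),\sigma(\cK_3)+\theta\}.
\end{equation}
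Each $\eps_e$ contributes $1-\theta$ to $\sigma$, and each element of $U$ contributes $1-2\theta\leq0$.

\begin{lemma}\label{l:base}
We have $\sigma(\Psi(0))\leq(1+\theta)n$. Moreover, $\tau$ is in the image of the map $H^n(\Psi(0))_{pn}\to H^n(\Omega^\bullet_S/\mm^{[p]}\Omega^\bullet_S)$ induced by $\rho$.
\end{lemma}

\begin{proof}
We have $R\Gamma(Y,\Psi(0))=R\Gamma(Y,\cC(\delta))\otimes^L_PK$. Also, $\Omega^\bullet_S\otimes_P^LK=\Omega^\bullet_S/\mm^{[p]}\Omega^\bullet_S$ has $\sigma=(1+\theta)n$.

Let $Z$ be a flat of rank $r$. The $p$-th powers of the $r$ equations of $V_Z$ act as zero on $\cC_{\cA^Z}(\delta)$. So $R\Gamma(\cC_{\cA^Z}(\delta))\otimes_P^LK$ is the tensor product of $R\Gamma(\Psi_{\cA^Z}(0))$ with an exterior algebra on $r$ generators of cohomological degree $-1$ and internal degree $p$. By induction on $n$, it has
\[
\sigma\leq(1+\theta)(n-r)+(1-\theta)r\leq(1+\theta)n-2\theta.
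\]
By Lemma \ref{l:blowup}, the cone of $\rho\otimes^L_PK$ satisfies the same bound. The first assertion follows from \eqref{eq:triangle}. The second holds because the cone has no $H^n$ in degree $pn$.
\end{proof}

\begin{definition}
Let $\omega\in\RR^E$ with $\omega_e\geq1-\theta$ for all $e$. A vector $c\in\{0,\ldots,p-1\}^E$ is \emph{$\omega$-admissible} if
\begin{equation}\label{eq:adm}
\lfloor c(J)/p\rfloor+\theta\leq\omega(J)\quad\text{for every $J\subset E$ with $c(J)\geq p$}.
\end{equation}
The \emph{excess} of $\cA$ is $\Delta(\cA)=\max_{J\subset E}\big(\omega(J)-\rk J\big)\geq0$.
\end{definition}

Admissibility is preserved when we decrease $c$, or restrict $c$ and $\omega$ to a subset of $E$. The rank of $J\subset E\setminus Z$ in $\cA^Z$ is $\rk(J\cup Z)-\rk Z$, so
\begin{equation}\label{eq:excess}
\Delta(\cA^Z)\leq\Delta(\cA)-\omega(Z)+\rk Z.
\end{equation}

\begin{proposition}\label{p:bound}
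\begin{enumerate}
\item If $c$ is $\omega$-admissible, then $\sigma(\Psi(c))\leq(1+\theta)n+\Delta(\cA)$.
\item If $c\in\NN^E$ and $\hat c=c+\one_j$ is $\omega$-admissible, then
\[
\sigma\big(\Psi(c)/\Psi(\hat c)\big)\leq(1+\theta)n+\Delta(\cA)-\theta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For a given arrangement, (1) follows from (2), Lemma \ref{l:base} and \eqref{eq:triangle}, by induction on $c(E)$. So it suffices to prove (2), assuming (1) in dimension less than $n$.

\medskip

{\bf We filter by the flats containing $j$.} The summands of $\Psi(c)$ and $\Psi(\hat c)$ with $j\in I$ coincide. Hence
\[
\Psi(c)/\Psi(\hat c)=\bigoplus_{I\not\ni j}\frac{\cC(\delta+c\setminus I)}{\cC(\delta+c\setminus I+\one_j)}\otimes\eps_I\Gamma(U).
\]
List the flats containing $j$ as $W_1,\ldots,W_k$, this time in order of nonincreasing rank, and put $\beta_t=[W_1]+\cdots+[W_t]$. Replacing the numerators by $\cC(\delta+c\setminus I+\beta_t)$ gives a filtration by subcomplexes. Its $t$-th quotient, with $Z=W_t$, is
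\[
Q_Z=\bigoplus_{I\not\ni j}\frac{\cC(b_I)}{\cC(b_I+[Z])}\otimes\eps_I\Gamma(U),\qquad b_I=\delta+c\setminus I+\beta_{t-1}.
\]
It is enough to bound $\sigma(Q_Z)$. Put $r=\rk Z$.

\medskip

{\bf We take initial forms.} Write $I=I'\cup I''$ with $I'\subset Z$ and $I''\subset E\setminus Z$. Every flat strictly containing $Z$ is among $W_1,\ldots,W_{t-1}$, and no flat contained in $Z$ is. So, in the notation of Lemma \ref{l:initial},
\[
b_I'=\delta+(c|_Z)\setminus I',\qquad b_I''=\delta+(c|_{E\setminus Z})\setminus I''.
\]
For $e\in Z$, the term $\eps_e\mapsto\ell_e^p$ of the differential is zero on $Q_Z$, because $p>c_e$ and $\ell_e$ vanishes on $D_Z$. Hence the differential of $Q_Z$ does not decrease $|I'|$, and we can filter $Q_Z$ by this number. In the associated graded complex, $\partial$ involves only the $\eps_e$ with $e\notin Z$.

Let $U'$ and $U''$ be the analogues of $U$ for $\cA_Z$ and $\cA^Z$. The projection $U\to K^{E\setminus Z}$ has kernel $U'$. Its image is $U''$, since a combination of the $\ell_e^p$ that vanishes on $V_Z$ is a combination of the $\ell_e^p$ with $e\in Z$. Choose a splitting $U=U'\oplus U''$, so that $\Gamma(U)=\Gamma(U')\otimes\Gamma(U'')$. By Lemma \ref{l:initial}, the associated graded complex of $Q_Z$ is
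\begin{equation}\label{eq:product}
\bigoplus_{I'\subset Z\setminus\{j\}}\Big(\cL_{\cA_Z}\big(\delta+(c|_Z)\setminus I'\big)\otimes\eps_{I'}\Gamma(U')\Big)\boxtimes\Psi_{\cA^Z}(c|_{E\setminus Z}),
\end{equation}
where the differential is zero on $\eps_{I'}\Gamma(U')$.

\medskip

{\bf We bound each factor.} Fix $I'$, and let $J=Z\setminus I'$, which contains $j$. The complex $\cL=\cL_{\cA_Z}(\delta+(c|_Z)\setminus I')$ lives in the single internal degree $1+c(J)=\hat c(J)$. By \eqref{eq:euler} it is acyclic unless $p$ divides $\hat c(J)$. In that case $\hat c(J)\geq p$, so \eqref{eq:adm} gives $\hat c(J)/p\leq\omega(J)-\theta$. By Corollary \ref{c:vanish}(1), $\cL$ has no cohomology above $H^r$. Therefore
\[
\sigma(\cL)\leq\omega(J)-\theta+\theta r.
\]
Next, $\sigma(\eps_{I'}\Gamma(U'))\leq(1-\theta)|I'|\leq\omega(I')$. Finally, the inductive hypothesis and \eqref{eq:excess} give
\[
\sigma\big(\Psi_{\cA^Z}(c|_{E\setminus Z})\big)\leq(1+\theta)(n-r)+\Delta(\cA)-\omega(Z)+r.
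\]
Since $\omega(J)+\omega(I')=\omega(Z)$, these three bounds add up to $(1+\theta)n+\Delta(\cA)-\theta$. This bounds every summand of \eqref{eq:product}, and hence $\sigma(Q_Z)$.
\end{proof}

\subsection{Conclusions}

From here on the field is arbitrary of characteristic $p$, and the linear forms need not span.

\begin{theorem}\label{t:main}
Let $(\ell_e)_{e\in E}$ be nonzero linear forms in $S=K[X_1,\ldots,X_n]$, and let $c_e$ be positive integers. Suppose that there are real numbers $\theta\in[1/2,1]$ and $\omega_e\geq1-\theta$ such that, for every $J\subset E$:
\begin{enumerate}
\item[(i)] $\omega(J)\leq\rk J$;
\item[(ii)] $\lfloor c(J)/p\rfloor+\theta\leq\omega(J)$ if $c(J)\geq p$.
\end{enumerate}
Then $\prod_{e\in E}\ell_e^{c_e-1}\notin\mm^{[p]}$.
\end{theorem}

\begin{proof}
We may extend $K$ to its algebraic closure. After a linear change of coordinates we may discard the unused variables, so that the $\ell_e$ form an arrangement $\cA$. Conditions (i) and (ii) for singletons give $c_e<p$. Thus $c$ is $\omega$-admissible, and $\Delta(\cA)=0$.

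Go from $0$ to $c$ by adding unit vectors. By Proposition \ref{p:bound}(2), each successive quotient of the complexes $\Psi$ has $\sigma<(1+\theta)n$, so it has no $H^n$ in degree $pn$. Hence $H^n(\Psi(c))_{pn}\to H^n(\Psi(0))_{pn}$ is surjective. By Lemma \ref{l:base}, $\tau$ comes from $H^n(\Psi(c))$.

Filter $\Psi(c)$ by the cohomological degree in $\TT$. The bottom piece is the subcomplex $\cC(\delta+c)$. The other pieces are sums of complexes $\cC(\delta+c\setminus I)[k]$ with $k\geq1$, and these have no $H^n$ by Corollary \ref{c:vanish}(1). So $H^n(\cC(\delta+c))\to H^n(\Psi(c))$ is surjective. Therefore $\tau$ is in the image of
\[
H^n(\cC(\delta+c))\to H^n(\cC(\delta))\xrightarrow{\ \rho\ }H^n(\Omega_S^\bullet)\to H^n(\Omega_S^\bullet/\mm^{[p]}\Omega_S^\bullet).
\]
All the $c_e$ are positive, so $\cC(\delta+c)\subset\cC(c)\subset\cC(\delta)$, and $\tau$ comes from $H^n(\cC(c))$. Since $\rho$ is the identity on $n$-forms, Corollary \ref{c:top} shows that $\tau=[g\,\ell^{c-1}dX]$ for some $g\in S$. Thus $\ell^{c-1}\notin\mm^{[p]}$.
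\end{proof}

\begin{cor}\label{c:dense}
Let $m\geq2$ and $a\geq0$ be integers with $(2m-2)(a+1)<p$. Let $(\ell_e)_{e\in E}$ be linear forms such that $|J|\leq m\rk J$ for all $J\subset E$.
\begin{enumerate}
\item We have $\prod_e\ell_e^a\notin\mm^{[p]}$.
\item If $K=\FF_p$ and each $T_e\subset\FF_p$ has at most $a$ elements, then there is $x\in\FF_p^n$ with $\ell_e(x)\notin T_e$ for all $e$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take $\theta=1-1/m$, $\omega_e=1/m$ and $c_e=a+1$. Condition (i) of Theorem \ref{t:main} is our hypothesis. For (ii), suppose that $s=\lfloor(a+1)|J|/p\rfloor\geq1$. Then $|J|>(2m-2)s$, so
\[
|J|\geq(2m-2)s+1=ms+m-1+(m-2)(s-1)\geq m(s+\theta).
\]

(2) This is the argument of \cite{AT}. We may assume $|T_e|=a$. The top degree part of $h=\prod_e\prod_{t\in T_e}(\ell_e-t)$ is $\prod_e\ell_e^a$. By (1), it contains a monomial with all exponents less than $p$. Reducing $h$ modulo the $X_i^p-X_i$ only replaces monomials by monomials of lower degree, so this monomial survives. Hence $h$ is not the zero function on $\FF_p^n$.
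\end{proof}

A union of $m$ bases satisfies $|J|\leq m\rk J$. For $m=2$ we obtain:

\begin{cor}\label{c:two}
If $p$ is odd and $\ell_1,\ldots,\ell_n$ are linearly independent, then
\[
(X_1\cdots X_n\,\ell_1\cdots\ell_n)^{(p-3)/2}\notin(X_1^p,\ldots,X_n^p).
\]
\end{cor}

\section{Nowhere-zero vectors, covers and permanents}

\begin{theorem}\label{t:ajt}
Let $p$ be a prime, and let $m\geq2$, $a\geq0$ be integers with $(2m-2)(a+1)<p$. Let $M_1,\ldots,M_m\in\GL_n(\FF_p)$, and let $T_{ij}\subset\FF_p$ be sets with at most $a$ elements. Then there is $x\in\FF_p^n$ such that $(M_ix)_j\notin T_{ij}$ for all $i$ and $j$.

In particular, for every prime $p\geq5$ and every $M\in\GL_n(\FF_p)$ there is $x\in\FF_p^n$ such that neither $x$ nor $Mx$ has a zero entry.
\end{theorem}

\begin{proof}
Apply Corollary \ref{c:dense}(2) to the rows of the matrices. For the last statement take $m=2$, $a=1$, $M_1$ the identity, $M_2=M$ and $T_{ij}=\{0\}$. The numerical condition is then $4<p$.
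\end{proof}

Together with the theorem of Alon and Tarsi for non-prime $q$, this gives a positive answer to Question \ref{q1} for all $q\geq4$.

\medskip

A cover is \emph{irredundant} if no proper subfamily is a cover.

\begin{theorem}\label{t:cover}
Let $p\geq5$ be a prime and $n\geq1$. Let $H_e=\{\ell_e=t_e\}$, $e\in E$, be an irredundant cover of $\FF_p^n$ by affine hyperplanes, such that the $\ell_e$ span the dual space. Then $|E|>\lceil p/4\rceil n$.
\end{theorem}

\begin{proof}
Let $m=\lceil p/4\rceil$, so that $m\geq2$ and $4(m-1)<p$. Suppose that $|E|\leq mn$. The function $J\mapsto|J|-m\rk J$ is then no larger at $E$ than at $\emptyset$, so it attains its maximum at some $Z\neq E$. By maximality,
\[
|J|\leq m\big(\rk(J\cup Z)-\rk Z\big)\quad\text{for all }J\subset E\setminus Z.
\]
Thus the restrictions of the $\ell_e$ with $e\notin Z$ to $V_Z=\bigcap_{e\in Z}\ker\ell_e$ satisfy the hypothesis of Corollary \ref{c:dense}, with $a=1$.

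By irredundancy, some point $x_0$ lies on no $H_e$ with $e\in Z$. The same is then true for every point of $x_0+V_Z$. By Corollary \ref{c:dense}(2), there is $x\in V_Z$ with $\ell_e(x)\neq t_e-\ell_e(x_0)$ for all $e\notin Z$. So $x_0+x$ is not covered, a contradiction.
\end{proof}

In characteristic $0$ the residue takes the place of the trace. By \eqref{eq:euler}, there are then no obstructions to raising a positive order of vanishing, and Section \ref{s:log} is all we need.

\begin{theorem}\label{t:kahn}
Let $K$ be a field of characteristic $0$, let $\ell_1,\ldots,\ell_n\in K[X_1,\ldots,X_n]$ be linearly independent linear forms, and let $a\geq0$. Then $(\ell_1\cdots\ell_n)^a$ contains a monomial with all exponents at most $a+1$.

In particular, if $M\in\GL_n(K)$, then some $n\times n$ submatrix of $[M\ M]$ has nonzero permanent.
\end{theorem}

\begin{proof}
We may assume that $K$ is algebraically closed. Consider the arrangement indexed by $E=E_1\sqcup E_2$, where $E_1$ indexes the $X_i$ and $E_2$ the $\ell_i$. Put $c_e=-(a+1)$ on $E_1$ and $c_e=a+1$ on $E_2$. For each flat $Z$, let $b(Z)=\min\{c(Z),1\}$.

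One passes from $b$ to $c$ by steps that increase one positive value by $1$. By Lemma \ref{l:initial} and \eqref{eq:euler}, each step has acyclic quotient. So $\cC(c)\subset\cC(b)$ is a quasi-isomorphism.

Let $\eta=dX/(X_1\cdots X_n)$. By (W2), its order along $D_Z$, as a section of $\Omega^n_Y(\log D)$, is $\rk Z-|Z\cap E_1|\geq0$. If $c(Z)>0$, then $|Z\cap E_1|<|Z\cap E_2|\leq\rk Z$, so this order is positive. Hence $\eta$ is a global section of $\cC^n(b)$. By Corollary \ref{c:top}, it has the same class in $H^n(Y,\cC(b))$ as a form
\[
\eta'=g\,\ell^{c-1}dX=\frac{g\,(\ell_1\cdots\ell_n)^a}{(X_1\cdots X_n)^{a+1}}\,\eta,\qquad g\in S.
\]

Let $T\subset V$ be the torus $X_1\cdots X_n\neq0$. A divisor $D_Z$ meets $\pi^{-1}(T)$ only if $Z\subset E_2$, and then $b(Z)=1$. So $\cC(b)=\cC(\delta)$ over $T$. Applying $\rho$, we see that $\eta-\eta'$ is exact on $T$. The coefficient of $\eta$ in an exact Laurent polynomial form is zero. Therefore $(X_1\cdots X_n)^{a+1}$ has coefficient $1$ in $g\,(\ell_1\cdots\ell_n)^a$, which proves the first assertion.

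For the second, take $a=1$ and let the $\ell_i$ be the rows of $M$. The coefficient of $X_1^{k_1}\cdots X_n^{k_n}$ in $\ell_1\cdots\ell_n$, multiplied by $k_1!\cdots k_n!$, is the permanent of the matrix in which the $j$-th column of $M$ is taken $k_j$ times.
\end{proof}

\section{Examples}

We end by comparing the bounds above with examples.

\begin{example}\label{e:hasse}
The exponent in Corollary \ref{c:two} cannot be increased, for any odd $p$. Let $t\in\overline{\FF}_p\setminus\{0,1\}$, and let $f=X_1X_2(X_1-X_2)(X_1-tX_2)$, a product of two bases. The polynomial $f^{(p-1)/2}$ has degree $2p-2$. So it lies outside $\mm^{[p]}$ exactly when the coefficient of $(X_1X_2)^{p-1}$ is nonzero. This coefficient is the Hasse invariant of the elliptic curve $y^2=x(x-1)(x-t)$. It vanishes at the supersingular values of $t$, and such values exist in every odd characteristic \cite[Theorem V.4.1]{Si}.
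\end{example}

\begin{example}
For odd $p$, the $p+1$ lines through the origin cover $\FF_p^2$, and their equations can be grouped into $(p+1)/2$ bases. So the conclusion of Theorem \ref{t:ajt} with $a=1$ fails for $m=(p+1)/2$, while we have proved it for $2\leq m\leq(p+3)/4$. For $p=3$ this is the usual counterexample to Question \ref{q1}.
\end{example}

\begin{example}
The hyperplanes $X_i=t$, for $1\leq i\leq n$ and $t\in\FF_p\setminus\{0\}$, together with $X_1+\cdots+X_n=0$, form an irredundant cover of $\FF_p^n$. With Theorem \ref{t:cover}, this gives
\[
\lceil p/4\rceil n+1\leq f_p(n)\leq(p-1)n+1\qquad(p\geq5).
\]
\end{example}

\begin{remark}
We do not determine the best constant in Theorem \ref{t:cover}, and we do not prove Kahn's conjecture in positive characteristic in general. The proof of Theorem \ref{t:kahn} needs only that $1,\ldots,(a+1)n-1$ are nonzero in $K$, so its first assertion also holds when $p\geq(a+1)n$. For an arbitrary odd $p$, Corollary \ref{c:two} gives a monomial of $(\ell_1\cdots\ell_n)^{(p-3)/2}$, and hence one of $\ell_1\cdots\ell_n$ when $p\geq5$, with all exponents at most $(p+1)/2$.
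\end{remark}

\begin{thebibliography}{99}

\bibitem{AT} N. Alon and M. Tarsi. A nowhere-zero point in linear mappings. \emph{Combinatorica}, 9:393--395, 1989.

\bibitem{DP} C. De Concini and C. Procesi. Wonderful models of subspace arrangements. \emph{Selecta Math. (N.S.)}, 1:459--494, 1995.

\bibitem{ESV} H. Esnault, V. Schechtman, and E. Viehweg. Cohomology of local systems on the complement of hyperplanes. \emph{Invent. Math.}, 109:557--561, 1992.

\bibitem{Eur} C. Eur. Cohomologies of tautological bundles of matroids. \emph{Selecta Math. (N.S.)}, 30, 2024.

\bibitem{Ha} N. Hara. A characterization of rational singularities in terms of injectivity of Frobenius maps. \emph{Amer. J. Math.}, 120:981--996, 1998.

\bibitem{Ja} F. Jaeger. Problem presented at the Sixth Hungarian Combinatorial Colloquium. In \emph{Finite and infinite sets (Eger, 1981)}, Colloq. Math. Soc. J\'anos Bolyai 37. North-Holland.

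\bibitem{KV} M. Koley and M. Varbaro. Gr\"obner deformation and $F$-singularities. arXiv preprint, 2021.

\bibitem{Li} L. Li. Wonderful compactification of an arrangement of subvarieties. \emph{Michigan Math. J.}, 58:535--563, 2009.

\bibitem{MS} V. B. Mehta and V. Srinivas. A characterization of rational singularities. \emph{Asian J. Math.}, 1:249--271, 1997.

\bibitem{NP} J. Nagy and P. P. Pach. The Alon--Jaeger--Tarsi conjecture via group ring identities. arXiv preprint, 2021.

\bibitem{NPT} J. Nagy, P. P. Pach, and I. Tomon. Hyperplane covers of finite spaces and applications. Preprint. See also their \emph{Additive bases, coset covers, and non-vanishing linear maps}, arXiv preprint, 2021.

\bibitem{Si} J. H. Silverman. \emph{The arithmetic of elliptic curves}. Graduate Texts in Mathematics 106. Springer, second edition, 2009.

\bibitem{Sz} B. Szegedy. Coverings of Abelian groups and vector spaces. \emph{J. Combin. Theory Ser. A}, 114:20--34, 2007.

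\bibitem{Ta} J. Tate. Homology of Noetherian rings and local rings. \emph{Illinois J. Math.}, 1:14--27, 1957.

\bibitem{WW} M. L. Wachs and J. W. Walker. On geometric semilattices. \emph{Order}, 2:367--385, 1986.

\bibitem{Yu1} Y. Yu. The permanent rank of a matrix. \emph{J. Combin. Theory Ser. A}, 85:237--242, 1999.

\bibitem{Yu2} Y. Yu. Note on the additive basis conjecture. arXiv preprint.

\end{thebibliography}

\end{document}
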